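# The p-Laplace equation can be solved with optimal complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every 1<p<∞ and d≥2 we construct a nonlinear multigrid step for the finite element p-Laplace equation. On any bisection mesh with N elements it costs O(N) operations. It contracts the energy error by a mesh-independent factor until that error falls below any prescribed fraction of the squared discretization error estimator. This yields an adaptive finite element method that converges at the optimal rate with respect to the total computational work. We assume neither regularity nor nondegeneracy of the solution.

## 1. Introduction

Let Ω⊂ℝ^d, d≥2, be a bounded polyhedral Lipschitz domain. Let 1<p<∞, ε≥0 and f∈L^{p'}(Ω). Let Ψ∈C¹(ℝ^d), and suppose that A=∇Ψ satisfies, for P≠Q,

$$
\begin{aligned}
(A(P)-A(Q))\cdot(P-Q)&\ge c_A(\varepsilon+|P|+|Q|)^{p-2}|P-Q|^2,\\
|A(P)-A(Q)|&\le C_A(\varepsilon+|P|+|Q|)^{p-2}|P-Q|.
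\end{aligned}\tag{1}
$$

We want to compute the minimizer $u\in W_0^{1,p}(\Omega)$ of

$$\mathcal J(v)=\int_\Omega \Psi(\nabla v)-fv .$$

The main example is the p-Laplacian, with Ψ(P)=|P|^p/p and ε=0. The case p=2 contains the diffusion laws A(P)=μ(|P|²)P of Heid and Wihler [HW], in which μ need not be monotone.

### Previous results

*Nondegenerate problems.* Heid and Wihler [HW] show that a damped Kačanov iteration contracts. The rate deteriorates with the ratio of the upper and lower ellipticity bounds. Uniformly contractive solvers of this kind give adaptive methods with optimal computational cost [GHPS, HPW, HPSV, MPS, BGLP]. That theory requires a strongly monotone operator that is Lipschitz, or locally Lipschitz [BBIMP]. It excludes the p-Laplacian for every p≠2.

*The p-Laplacian with exact solves.* Diening and Kreuzer [DK] proved linear convergence of the adaptive method. Belenki, Diening and Kreuzer [BDK] proved optimal rates with respect to the number of elements. Both assume that the discrete nonlinear problems are solved exactly.

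*Solvers for the p-Laplacian.*

- Relaxed Kačanov iterations [DFTW, BDS] contract at a rate that depends on the relaxation. The proven overall rate is algebraic in the number of linear solves.
- For Schwarz methods there are sublinear bounds [TX]. There is also an asymptotic linear rate, depending on the discrete solution, if its gradient does not vanish [LP].
- Loisel's barrier method takes O(√N) Newton steps, up to logarithms [L1]. His multigrid barrier method takes polylogarithmically many [L2]. The latter result assumes quasi-uniform meshes, and smoothness and reverse Hölder properties of the central path.
- For the related convex flow problems on graphs there are randomized high-accuracy algorithms with running time $N^{1+o(1)}$ [CKL].

To my knowledge, no solver with proven linear cost was known, even on uniform meshes, and no adaptive method was known to have optimal cost.

### Results

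Let $\mathcal T_\circ$ be a conforming triangulation of Ω satisfying the matching condition of [S2]. Let 𝕋 be the set of its conforming refinements by newest vertex bisection. A mesh is given together with its bisection forest.

For 𝒯∈𝕋, let S(𝒯) be the space of continuous piecewise affine functions vanishing on ∂Ω. Let $u_{\mathcal T}$ minimize 𝒥 over S(𝒯). The *iteration error* of v∈S(𝒯) is

$$D(v)=\mathcal J(v)-\mathcal J(u_{\mathcal T}).$$

Put $h_X=|X|^{1/d}$ and

$$F(P)=(\varepsilon+|P|)^{(p-2)/2}P,\qquad \varphi_b^\sharp(y)=(b^{p-1}+y)^{p'-2}y^2 .$$

With [·] denoting jumps, the residual estimator of [DK] is, up to equivalence,

$$\eta_{\mathcal T}(v,X)^2=h_X\int_{\partial X\cap\Omega}|[F(\nabla v)]|^2+\int_X\varphi^\sharp_{\varepsilon+|\nabla v|}(h_X|f|).$$

We write $\eta_{\mathcal T}(v,\mathcal U)^2$ for the sum over X∈𝒰 and $\eta_{\mathcal T}(v)^2$ for the sum over all X∈𝒯. We write ξ(v)² for the sum of the jump terms alone.

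We count operations in real arithmetic. Fixed powers, evaluations of Ψ and A, and the element integrals involving f have unit cost. These integrals are explicit if f is piecewise constant on $\mathcal T_\circ$. Constants depend only on p, $c_A$, $C_A$, $\mathcal T_\circ$ and the parameters named. They do not depend on ε, f, the mesh or the iterate.

**Theorem 1 (solver).** *For every λ∈(0,1] there are $c_\lambda>0$ and a deterministic algorithm with the following property. Given 𝒯∈𝕋 and v∈S(𝒯), it computes in at most C·#𝒯 operations a function $\mathsf Sv\in S(\mathcal T)$ such that $\mathcal J(\mathsf Sv)\le\mathcal J(v)$ and*

$$D(v)\ge\lambda\,\xi(v)^2\quad\Longrightarrow\quad D(\mathsf Sv)\le(1-c_\lambda)D(v).$$

**The adaptive method.** Fix θ,λ∈(0,1] and start from $\mathcal T^0=\mathcal T_\circ$, v⁰=0. Given (𝒯ⁿ,vⁿ), compute $\eta_n=\eta_{\mathcal T^n}(v^n)$ and $\mathsf Sv^n$.

- If $\mathcal J(v^n)-\mathcal J(\mathsf Sv^n)>c_\lambda\lambda\eta_n^2$, keep the mesh and set $v^{n+1}=\mathsf Sv^n$.
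- Otherwise choose a smallest set $\mathcal M_n\subset\mathcal T^n$ with $\eta_{\mathcal T^n}(v^n,\mathcal M_n)^2\ge\theta\eta_n^2$. Let $\mathcal T^{n+1}$ be the coarsest conforming refinement that bisects these elements, and set $v^{n+1}=v^n$.

Let $W_n$ be the total number of operations used to reach (𝒯ⁿ,vⁿ). Define

$$\|u\|_s=\sup_{N\ge0}\,(N+1)^s\min\{\eta_{\mathcal T}(u_{\mathcal T}):\mathcal T\in\mathbb T,\ \#\mathcal T-\#\mathcal T_\circ\le N\}.$$

For the p-Laplacian the estimator is equivalent to error plus oscillation [DK, BDK], so this is the usual approximation class.

**Theorem 2 (optimal complexity).** *For all θ,λ∈(0,1] there are γ>0 and ϱ<1 such that*

$$\Delta_n=\mathcal J(v^n)-\mathcal J(u)+\gamma\eta_n^2$$

*satisfies $\Delta_{n+1}\le\varrho\Delta_n$. There is θ₀>0 such that, if θ,λ≤θ₀, then for every s>0 and n≥1,*

$$\|F(\nabla u)-F(\nabla v^n)\|_{L^2}+\eta_n\le C_{s,\theta,\lambda}\big(\|u\|_s+\Delta_0^{1/2}\big)\,W_n^{-s}.$$

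Thus every rate that the best meshes attain with respect to their size, with exact solves for free, is attained with respect to total work.

These are complexity theorems. The constants from the proof are large, and I make no claim about practical performance. Theorem 1 asserts no uniform contraction below the level λξ(v)², and Theorem 2 does not need one.

### Idea of the proof

A Kačanov step computes a correction w from a linear equation with coefficient $a^{p-2}$, where a=ε+|∇v|. We use the coefficient $(b+|\nabla w|)^{p-2}$ instead, with a suitable b≥a. Correction problems of this mixed type are familiar from shifted N-functions [DE] and from ℓ_p regression [AKPS].

The coefficient a can have arbitrary contrast, which obstructs multigrid. The key observation is that a may be changed freely within the discretization error, and that this same error controls the jumps of $a^{p/2}$. We can therefore choose b so that coarsening by a factor k changes $b^p$ by a factor O(k). A coarse correction then loses a factor $O(k^{|p-2|/p})$ in efficiency but is k times cheaper. Since

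$$|p-2|/p<1\qquad\text{for all }1<p<\infty,$$

a recursive cycle in the style of [AV] has linear cost.

Strongly graded meshes do not shrink enough under ordinary coarsening. Section 3 deals with this by cutting them along thin layers.

## 2. Preliminaries

An integer k≥2 will be fixed in Section 5. Until then, the constants in ≲, ≈, c and C are **independent of k**, while $c_k$ and $C_k$ may depend on it.

### Scalar inequalities

Put $p_-=\min(p,2)$ and $p_+=\max(p,2)$. For b≥0 let

$$\varphi_b(t)=\int_0^t(b+x)^{p-2}x\,dx,\qquad t_b(y)=(b^{p-1}+y)^{p'-2}y .$$

Then $\varphi_b$ is convex and $\varphi_b^\sharp(y)=y\,t_b(y)$. Uniformly in b, and for 0<τ≤1,

$$
\varphi_b(t)\approx t\varphi_b'(t),\qquad
\tau^{p_+-1}\varphi_b'(t)\le\varphi_b'(\tau t)\le\tau^{p_--1}\varphi_b'(t),\qquad
\varphi_b'(t_b(y))\approx y. \tag{2}
$$

In particular $\varphi_b(\tau t)\le\tau^{p_-}\varphi_b(t)$ and $\varphi_b(2t)\lesssim\varphi_b(t)$.

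A standard consequence of (1), see [DE, DK], is

$$\Psi(Q)-\Psi(P)-A(P)\cdot(Q-P)\approx\varphi_{\varepsilon+|P|}(|Q-P|)\approx|F(Q)-F(P)|^2. \tag{3}$$

This also applies to $\Psi=\varphi_b(|\cdot|)$, with ε=b. It gives $D(v)\approx\|F(\nabla v)-F(\nabla u_{\mathcal T})\|_{L^2}^2$, and the same statement for u. It also gives

$$|(\varepsilon+|P|)^{p/2}-(\varepsilon+|Q|)^{p/2}|\lesssim|F(P)-F(Q)|. \tag{4}$$

We use Young's inequality in the form

$$yt\le\Lambda\varphi_b^\sharp(y)+C\Lambda^{1-p_-}\varphi_b(t)\qquad(\Lambda\ge1). \tag{5}$$

It is trivial if $t\le\Lambda t_b(y)$. Otherwise $y\lesssim\varphi_b'(t/\Lambda)$, and (2) applies.

Finally, we need the change of shift

$$\varphi_a(t)\lesssim\varphi_b(t)+|a^{p/2}-b^{p/2}|^2,\qquad
\varphi^\sharp_a(y)\lesssim\varphi^\sharp_b(y)+|a^{p/2}-b^{p/2}|^2. \tag{6}$$

The first inequality is clear if a+t and b+t are within a factor 3. Otherwise max(a,b)≥3min(a,b)+2t, so $\varphi_a(t)\lesssim\max(a,b)^p\lesssim|a^{p/2}-b^{p/2}|^2$. The second inequality is the first one with exponent p′ and shifts $a^{p-1}$, $b^{p-1}$.

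### Meshes

Elements are closed, and two elements *touch* if they intersect. Graph distance and connectedness in a mesh refer to touching. For an element Y, let $N^\ell(Y)$ be the union of the elements of its mesh within graph distance ℓ of Y. We use the following standard facts.

**(G1)** The meshes are uniformly shape regular, with $h_X\approx\operatorname{diam}X\approx2^{-\operatorname{gen}(X)/d}$, where gen is the generation. Vertex stars are connected through faces. Each element touches O(1) others, whose generations differ from its own by at most a constant q≥1. Points of $\overline\Omega$ within distance $ch_Y$ of Y lie in N¹(Y).

**(G2)** If X is created in forming the coarsest conforming refinement that bisects an element S, then gen X≤gen S+1 and dist(X,S)≲$h_X$ [S2, §5]. This refinement costs O(1) per bisection.

**(G3)** In any sequence of refinements starting from $\mathcal T_\circ$, the number of added elements is at most a constant times the total number of marked elements [S2, §6]. Any two meshes 𝒯, 𝒯′ have a common refinement with at most $\#\mathcal T+\#\mathcal T'-\#\mathcal T_\circ$ elements [CKNS].

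The Scott–Zhang operator $I:W_0^{1,1}(\Omega)\to S(\mathcal T)$ satisfies [SZ, DR]

$$|\nabla Iw|_Y\lesssim\frac1{|Y|}\int_{N^1(Y)}|\nabla w|,\qquad
\|w-Iw\|_{L^\infty(Y)}\lesssim h_Y\|\nabla w\|_{L^\infty(N^1(Y))}, \tag{7}$$

$$\int_{\partial Y}|w-Iw|\lesssim\int_{N^1(Y)}|\nabla w|,\qquad
\int_Y\varphi_b\Big(\frac{|w-Iw|}{h_Y}\Big)\lesssim\int_{N^1(Y)}\varphi_b(|\nabla w|). \tag{8}$$

Here $|\nabla z|_Y$ is the constant value of |∇z| on Y. Moreover, Iw=w on Y if w is 𝒯-piecewise affine on N¹(Y).

## 3. Coarse spaces of geometrically decreasing size

Fix 𝒯∈𝕋 with N elements. Its forest 𝔽 consists of its elements and their ancestors, so #𝔽≤2N. For S∈𝔽, let n(S) be the number of elements of 𝒯 contained in S. Call S *j-heavy* if $n(S)>k^j$.

Let $\mathcal T_j$ be the coarsest conforming mesh in which all j-heavy simplices are bisected. Let L≥1 be the least integer with $k^L\ge N$. The meshes are nested, with $\mathcal T_0=\mathcal T$ and $\mathcal T_L=\mathcal T_\circ$. Each element of $\mathcal T_j$ contains at most $k^j$ elements of 𝒯. For $X\in\mathcal T_j$, let $\hat X$ be the element of $\mathcal T_{j+1}$ containing it.

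### Bands

Give X the *index* ⌊gen(X)/q⌋. The indices of touching elements differ by at most one. A *band* of $\mathcal T_j$ is a connected component of the set of elements with a given index.

A band is *short* if it has at most M elements, and *long* otherwise. The constant M is fixed in Lemma 4. An element is *bulk* if its band is long or touches a long band.

The next lemma is the usual counting argument for net trees, cf. [HM].

**Lemma 3.** *Let Z⊂ℝ^d be finite and Λ≥1. In any mesh, at most $C_\Lambda\#Z$ elements X admit points z,z′∈Z within distance $\Lambda h_X$ of X with $|z-z'|\ge h_X/\Lambda$.*

*Proof.* Choose maximal $2^{-i}$-separated subsets $Z^i\subset Z$, i∈ℤ, with $Z^i\subset Z^{i+1}$. Given X, choose i with $2^{-i}\approx h_X$. Let ℓ be a large constant depending on Λ.

The points z and z′ lie within $2^{-i-\ell}$ of two distinct points of $Z^{i+\ell}$. These two points are less than $2^{-i+\ell}$ apart, so one of them is not in $Z^{i-\ell}$. Charge X to that point.

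A point that first appears in $Z^{i'}$ is charged only by elements of size comparable to $2^{-i'}$ at distance $O(2^{-i'})$ from it. There are at most $C_\Lambda$ of these. ∎

**Lemma 4.** *There is $M\ge\#\mathcal T_\circ$, independent of k, such that for 1≤j<L the mesh $\mathcal T_j$ has $O(N/k^j)$ bulk elements. There is also a constant $M_k\ge M$ such that each patch N¹(Y), $Y\in\mathcal T_{j+1}$, contains at most $M_k$ of them.*

*Proof.* Let Z consist of the barycentres of the initial simplices and of the minimal j-heavy simplices. The minimal j-heavy simplices have disjoint interiors. Hence $\#Z\lesssim N/k^j$, and each element of $\mathcal T_{j+1}$ contains at most k+2 points of Z.

The mesh $\mathcal T_j$ arises by bisecting the j-heavy simplices successively. Each of them contains a point of Z. By (G2), every $X\in\mathcal T_j$ therefore satisfies dist(X,Z)≲$h_X$.

Let X lie in a long band. Choose a connected set of M+1 elements of this band that contains X. They all have size ≈$h_X$, and each has a point of Z within distance $Ch_X$. These constants do not depend on M. If all these points were within $h_X$ of one another, the M+1 elements would fit in a ball of radius $Ch_X$. Fix M so large that this is impossible. Then X satisfies the condition of Lemma 3 with some Λ=Λ(M).

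Every bulk element is within graph distance M of a long band, so it satisfies the same condition with a larger Λ. Lemma 3 gives the first claim.

For the second claim, let c be small. Only O(1) elements X⊂N¹(Y) have $h_X>ch_Y$. For the others, z and z′ lie in N²(Y), by (G1). Apply Lemma 3 to Z∩N²(Y), which has O(k) points. ∎

### Active elements

Choose $r_\Omega>0$ such that every component of $\mathbb R^d\setminus\overline\Omega$ has diameter greater than $2r_\Omega$. For 1≤j≤L, make the following definitions in $\mathcal T_j$.

- A band is *dead* if it is short and has even index.
- Remove the dead bands. A connected component of the remaining elements is *small* if it has at most $M_k$ elements and Euclidean diameter less than $r_\Omega$.
- The *active* set $\mathcal A_j$ consists of the elements of the components that are not small.

Put $\mathcal A_0=\mathcal T$ and

$$V_j=\{v\in S(\mathcal T_j):\nabla v=0\text{ outside }\mathcal A_j\}.$$

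Then V₀=S(𝒯). The mesh $\mathcal T_L$ is a single dead band, so $V_L=\{0\}$.

**Lemma 5.** *For 0≤j<L we have $\#\mathcal A_j\le C_kN/k^j$, and $h_{\hat X}\le C_kh_X$ for all $X\in\mathcal A_j$.*

*Proof.* For j=0, the simplex $\hat X$ contains at most k elements of 𝒯, so fewer than k bisections lead from $\hat X$ to X.

Let j≥1. An active component with at most $M_k$ elements has diameter at least $r_\Omega$. Its elements therefore have size at least $c_k$. A mesh has at most $C_k$ such elements, and they satisfy the second claim.

Two distinct odd bands never touch. So a component without a long band is a single short band, and every component with more than $M_k$ elements consists of bulk elements. Lemma 4 now gives the count.

If X lies in such a component, take a connected subset of $M_k+1$ elements containing X. Its diameter is at most $C_kh_X$. By Lemma 4 it leaves $N^1(\hat X)$, so its diameter is at least $ch_{\hat X}$. ∎

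**Lemma 6.** *Let g be a piecewise constant vector field on a mesh 𝒯′, extended by zero to ℝ^d. Suppose that g has no tangential jump across any face, including boundary faces, and that its support has diameter less than $r_\Omega$. Then g=∇w for some w∈S(𝒯′).*

*Proof.* The field is curl free on ℝ^d, so g=∇w with w Lipschitz. Its support lies in a ball of radius $r_\Omega$. Since d≥2, we may take w=0 outside that ball. The function w is constant on each component of $\mathbb R^d\setminus\overline\Omega$, and no such component fits in the ball. Hence w=0 outside Ω. ∎

### Transfer between levels

For j≥1, choose a vertex $x_B$ in each dead band B, on ∂Ω if possible. For $z\in S(\mathcal T_j)$, define $\Phi_jz\in S(\mathcal T_j)$ by replacing the values at all vertices of each dead band B by $z(x_B)$. This is well defined because distinct dead bands share no vertex. Summing differences along edges of the band gives, for $X\in\mathcal T_j$,

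$$h_X^{-1}\|z-\Phi_jz\|_{L^\infty(X)}+|\nabla\Phi_jz|_X\lesssim\|\nabla z\|_{L^\infty(N^M(X))}. \tag{9}$$

The gradient of $\Phi_jz$ vanishes on dead bands. By Lemma 6, its restriction to a small component 𝒞 is therefore the gradient of some $z_{\mathcal C}\in S(\mathcal T_j)$. Define

$$\Pi_jz=\Phi_jz-\sum_{\mathcal C\text{ small}}z_{\mathcal C}.$$

Thus $\nabla\Pi_jz$ equals $\nabla\Phi_jz$ on $\mathcal A_j$ and vanishes elsewhere. In particular, $\Pi_j$ is a projection onto $V_j$. Let Π₀ be the identity.

The prolongation is $\Pi_j:V_{j+1}\to V_j$. The restriction is

$$R_j=\Pi_{j+1}I_{j+1}:V_j\to V_{j+1},$$

where $I_{j+1}$ is the Scott–Zhang operator of $\mathcal T_{j+1}$.

We need two neighbourhood relations.

- $X\in\mathcal A_j$ and $Y\in\mathcal A_{j+1}$ are *linked*, written X∼Y, if $X\subset N^{M+1}(Y)$.
- $X,X'\in\mathcal A_j$ are *near* if $\hat X$ and $\hat X'$ have graph distance at most $\ell_k=2M+M_k+1$.

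Each X is linked to O(1) coarse elements Y, and $\sum_{X\sim Y}|X|\lesssim|Y|$. By Lemma 5, near or linked elements have sizes within a factor $C_k$, and each element is near or linked to at most $C_k$ others.

**Proposition 7.** *Let $v\in V_j$, $z\in V_{j+1}$, $X\in\mathcal A_j$ and $Y\in\mathcal A_{j+1}$. Then*

$$|\nabla\Pi_jz|_X\lesssim\sum_{Y':\,X\sim Y'}|\nabla z|_{Y'},\qquad
|\nabla R_jv|_Y\lesssim\frac1{|Y|}\sum_{X':\,X'\sim Y}|X'|\,|\nabla v|_{X'}. \tag{10}$$

*There is a finite family $\mathcal B_j\subset V_j\setminus\{0\}$ with the following properties.*

*(a) For each $\psi\in\mathcal B_j$, the elements on which ∇ψ≠0 are mutually near. On each element, at most $C_k$ of the gradients ∇ψ are nonzero.*

*(b) Every $v\in V_j$ has a decomposition*

$$v=\Pi_jR_jv+\sum_{\psi\in\mathcal B_j}c_\psi\psi,\qquad
|c_\psi\nabla\psi|_X\le C_k\max_{X'\text{ near }X}|\nabla v|_{X'}. \tag{11}$$

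*Proof.* Passing to ancestors does not increase graph distance. So (10) follows from (7) and (9).

Let $\mathcal B_j$ consist of the nonzero functions $\Pi_j\chi$, where χ is of one of two kinds:

1. χ is a hat function of $S(\mathcal T_j)$.
2. For a small component 𝒞 of level j+1, χ belongs to a fixed basis of the functions in $S(\mathcal T_{j+1})$ whose gradient is supported in 𝒞. The basis is chosen with L²-orthogonal gradients.

Property (a) follows from (9).

For (b), put $z=I_{j+1}v$ and $w=v-\Phi_{j+1}z$. Since $\Pi_jv=v$,

$$v-\Pi_jR_jv=\Pi_jw+\sum_{\mathcal C}\Pi_jz_{\mathcal C}.$$

Expand $w=\sum_xw(x)\chi_x$ in hat functions. If $\nabla\Pi_j\chi_x\ne0$ on X, then $x\in N^M(\hat X)$ and $|\nabla\Pi_j\chi_x|_X\lesssim1/h_X$. By (7) and (9),

$$|w(x)|\lesssim h_{\hat X}\|\nabla v\|_{L^\infty(N^{2M+1}(\hat X))}.$$

Lemma 5 now gives the bound in (11) for these terms.

Expand each $z_{\mathcal C}$ in its basis. The elements of 𝒞 are bounded in number and comparable in size, with constants $C_k$. By orthogonality, the gradient of each term is therefore at most $C_k\|\nabla z_{\mathcal C}\|_{L^\infty}$. By (7) and (9), this is at most $C_k$ times the maximum of |∇v| within graph distance M+1 of 𝒞. After applying $\Pi_j$, the term affects X only if $\hat X$ is within graph distance M of 𝒞. This gives (11) for the remaining terms. ∎

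## 4. The coefficients on all levels

Let ω≥0 be piecewise constant on 𝒯, and put

$$\xi_\omega^2=\sum_{X\in\mathcal T}h_X\int_{\partial X\cap\Omega}[\omega]^2 .$$

From now on we regard the sets $\mathcal A_j$ as disjoint, taking a separate copy of a simplex for each level on which it is active.

**Proposition 8.** *There are numbers $b_X\ge0$, for $X\in\bigcup_j\mathcal A_j$, such that*

$$b_X\le C_kb_{X'}\quad\text{if }X,X'\text{ are near}, \tag{12}$$

$$b_Y^p\lesssim k\,b_X^p\quad\text{if }X\sim Y,\qquad\qquad
\sum_{X:\,X\sim Y}|X|\,b_X^p\lesssim|Y|\,b_Y^p, \tag{13}$$

$$\sum_{X\in\mathcal A_0}\int_X|b_X^{p/2}-\omega|^2\le C_k\xi_\omega^2. \tag{14}$$

*Given the active sets and the two relations, they can be computed in $C_kN$ operations.*

*Proof.* Let $\omega_X$ be the mean of ω over X. For $X\in\mathcal A_j$ put

$$o_X^2=\sum_{X'\text{ near }X}|\omega_X-\omega_{X'}|^2+\sum_{Y\in\mathcal A_{j+1}:\,X\sim Y}|\omega_X-\omega_Y|^2 .$$

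*Step 1: oscillation on level j.* We claim that

$$\sum_{X\in\mathcal A_j}|X|\,o_X^2\le C_kk^j\xi_\omega^2. \tag{15}$$

Let $\tilde\omega$ be continuous and piecewise affine on 𝒯, with each nodal value taken from ω on an adjacent element. By (G1), with h the mesh size function of 𝒯,

$$\|\omega-\tilde\omega\|_{L^2}^2+\|h\nabla\tilde\omega\|_{L^2}^2\lesssim\xi_\omega^2 .$$

The patch $U=N^{\ell_k}(\hat X)$ is a face-connected union of at most $C_k$ shape regular simplices. It contains $n\le C_kk^j$ elements of 𝒯. The Sobolev–Poincaré inequality, followed by Hölder's inequality for the sum over these n elements, gives

$$\inf_c\|\tilde\omega-c\|_{L^2(U)}^2\le C_k\|\nabla\tilde\omega\|_{L^{2d/(d+2)}(U)}^2\le C_kn^{2/d}\|h\nabla\tilde\omega\|_{L^2(U)}^2 .$$

Every simplex occurring in $o_X$ lies in U and has measure at least $c_k|U|$. Hence $|X|o_X^2\le C_k\inf_c\|\omega-c\|^2_{L^2(U)}$. The patches overlap at most $C_k$ times, and $n^{2/d}\le n$. This proves (15).

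*Step 2: a majorant.* This step is a discrete relative of Rubio de Francia's construction of A₁ weights. For $X\in\mathcal A_j$ set

$$\mu^0_X=(2k)^{-j}|X|\,o_X^2 .$$

By (15), $\|\mu^0\|_1\le C_k\xi_\omega^2$. Define a nonnegative matrix Γ by

$$\Gamma_{XY}=\gamma\frac{|X|}{|Y|},\quad\Gamma_{YX}=\frac{\gamma}{2k}\quad(X\sim Y),\qquad\Gamma_{XX'}=\gamma_k\quad(X,X'\text{ near}),$$

with all other entries zero. Choose γ>0 independent of k, and $\gamma_k>0$, so that all column sums are at most 1/4.

We construct a vector μ with

$$\mu\ge\mu^0,\qquad\mu\ge\Gamma\mu,\qquad\|\mu\|_1\le4\|\mu^0\|_1 .$$

If μ⁰=0, take μ=0. Otherwise let $\bar\mu$ be the mean of the entries of μ⁰, and start from $\mu_X=\mu_X^0+\bar\mu$. As long as some X has $\mu_X<(\Gamma\mu)_X$, double $\mu_X$.

The inequality $\mu\le\mu^0+\bar\mu+2\Gamma\mu$ is preserved. Summing it shows that $\|\mu\|_1\le4\|\mu^0\|_1$ throughout. Each doubling adds at least $\bar\mu$ to $\|\mu\|_1$. So there are at most $4\sum_j\#\mathcal A_j\le C_kN$ doublings. After each one, at most $C_k$ inequalities need to be rechecked. The means $\omega_X$ are computed in one pass through 𝔽.

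*Step 3: the coefficients.* For $X\in\mathcal A_j$ define $e_X\ge0$ and $b_X$ by

$$\mu_X=(2k)^{-j}|X|\,e_X^2,\qquad b_X^{p/2}=\omega_X+e_X .$$

Then $e_X\ge o_X$. The inequality μ≥Γμ gives

$$e_X\le C_ke_{X'}\quad(X,X'\text{ near}),\qquad
e_Y^2\le\frac{2k}\gamma e_X^2\quad(X\sim Y),\qquad
\gamma\sum_{X\sim Y}|X|e_X^2\le|Y|e_Y^2 .$$

We also have $|\omega_X-\omega_{X'}|\le e_{X'}$ for near pairs and $|\omega_X-\omega_Y|\le e_X$ for X∼Y. Together these give (12) and (13). The left side of (14) is at most $\|\mu\|_1$. ∎

Define the level energies and the loss factor by

$$E_j(v)=\sum_{X\in\mathcal A_j}|X|\,\varphi_{b_X}(|\nabla v|_X),\qquad\kappa=k^{|p-2|/p}.$$

**Lemma 9.** *Let $v\in V_j$, $z\in V_{j+1}$ and 0<τ≤1.*

*If p≥2, then $E_j(\Pi_jz)\lesssim E_{j+1}(z)$ and $E_{j+1}(R_jv)\lesssim\kappa E_j(v)$.*

*If p<2, then $E_j(\tau\Pi_jz)\lesssim(\kappa\tau^2+\tau^p)E_{j+1}(z)$ and $E_{j+1}(R_jv)\lesssim E_j(v)$.*

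*Proof.* Fix $Y\in\mathcal A_{j+1}$. For X∼Y let $\beta_X=\max(1,b_X/b_Y)$. If $b_Y=0$, then $b_X=0$ by (13), and we put $\beta_X=1$. By (13),

$$\sum_{X\sim Y}|X|\beta_X^p\lesssim|Y|,\qquad b_Y\lesssim k^{1/p}b_X .$$

In each case below we obtain a local estimate for Y and then sum over Y, using that each X has O(1) links.

Let p≥2. Then $\varphi_{b_X}\le\beta_X^{p}\varphi_{b_Y}$, and (10) gives the first estimate. Also $\varphi_{b_Y}\lesssim\kappa\varphi_{b_X}$, and (10) with Jensen's inequality gives the second.

Let p<2. If $t\ge b_Y$, then

$$\varphi_{b_X}(\tau t)\le\tau^pt^p\lesssim\tau^p\varphi_{b_Y}(t).$$

If $t<b_Y$, then

$$\varphi_{b_X}(\tau t)\le b_X^{p-2}\tau^2t^2\lesssim\kappa\tau^2\varphi_{b_Y}(t).$$

With (10) this gives the first estimate.

For the second, put $g=|\nabla R_jv|_Y$ and $y=\varphi_{b_Y}'(g)$, and let 0<δ≤1. If $t>\delta\beta_Xg$, then

$$\varphi'_{b_X}(t)\ge\varphi'_{\beta_Xb_Y}(\delta\beta_Xg)=\beta_X^{p-1}\varphi'_{b_Y}(\delta g)\ge\delta y .$$

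Hence $yt\lesssim\delta^{-1}\varphi_{b_X}(t)+\delta\beta_X\varphi_{b_Y}(g)$ for all t≥0. By (10),

$$|Y|\varphi_{b_Y}(g)\lesssim\sum_{X\sim Y}|X|\,y\,|\nabla v|_X
\lesssim\delta^{-1}\sum_{X\sim Y}|X|\varphi_{b_X}(|\nabla v|_X)+\delta|Y|\varphi_{b_Y}(g).$$

Choose δ small and absorb the last term. ∎

## 5. The multigrid cycle

For a linear functional r on $V_j$, let

$$G_j(r)=\max_{v\in V_j}\big(r(v)-E_j(v)\big).$$

**Proposition 10.** *There are procedures $\mathrm{Solve}_j$, 0≤j≤L, which for every r return $v\in V_j$ with*

$$r(v)-E_j(v)\ge\tfrac12G_j(r).$$

*For j<L, the procedure $\mathrm{Solve}_j$ makes m≤Cκ calls to $\mathrm{Solve}_{j+1}$ and at most $C_k$ sweeps over $\mathcal B_j$.*

*Proof.* $\mathrm{Solve}_L$ returns 0. Let j<L, and write $E=E_j$, g=r−E and $G=G_j(r)$. Let v* be the maximizer of g. We start from v=0 and accept a proposed update only if it increases g. So we may assume G>0. The value G is used only in the analysis.

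*Basic estimates.* If g(v)≥0, then

$$G\ge g(v/2)\ge(2^{-1}-2^{-p_-})E(v).$$

Hence all iterates satisfy

$$E(v)+E(v^*-v)\lesssim G. \tag{16}$$

Let ρ=r−E′(v) be the residual. By (3),

$$g(v+\tau w)-g(v)\ge\tau\rho(w)-C\sum_X|X|\,\varphi_{b_X+|\nabla v|_X}(\tau|\nabla w|_X). \tag{17}$$

For p<2, the function $\varphi_b$ decreases in b. For p≥2 we have $t^p\lesssim\varphi_b(t)$, and therefore

$$\varphi_{b+x}(t)\lesssim\varphi_b(t)+x^{p-2}t^2\lesssim\varphi_b(t)+\varphi_b(x).$$

So for τ≤1 the sum in (17) is at most

$$E(\tau w)\quad(p<2),\qquad\qquad C\tau^2(E(w)+G)\quad(p\ge2). \tag{18}$$

*Smoothing.* Normalize each $\psi\in\mathcal B_j$ so that $\|\nabla\psi\|_{L^\infty}=1$, and let $X_\psi$ be an element where this maximum is attained. Put

$$y_\psi=\frac{|\rho(\psi)|}{|X_\psi|},\qquad
w=\sum_\psi\operatorname{sign}(\rho(\psi))\,t_{b_{X_\psi}}(y_\psi)\,\psi,$$

$$\sigma(v)=\rho(w)=\sum_\psi|X_\psi|\,\varphi^\sharp_{b_{X_\psi}}(y_\psi).$$

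By Proposition 7(a), (12) and (2), we have $E(w)\le C_k\sigma(v)$.

Decompose v*−v as in (11). Then (12) and (16) give $\sum_\psi E(c_\psi\psi)\le C_kG$. By (5),

$$\sum_\psi|c_\psi\rho(\psi)|\le\Lambda\sigma(v)+C_k\Lambda^{1-p_-}G .$$

Choosing Λ large, we find $\delta_k>0$ such that

$$\sigma(v)\le\delta_kG\quad\Longrightarrow\quad\sum_\psi|c_\psi\rho(\psi)|\le G/4. \tag{19}$$

By (17) and (18),

$$g(v+\tau w)-g(v)\ge\tau\sigma(v)-C_k\tau^{p_-}(\sigma(v)+G).$$

So there is a fixed step size $\tau_k$ such that the update $v+\tau_kw$ gains at least $c_kG$ whenever $\sigma(v)>\delta_kG$.

Perform a fixed number $\nu_k>1/c_k$ of these smoothing steps. Then **return to the iterate from which the smallest gain was made**. The gains are nonnegative and sum to at most G, so this iterate satisfies $\sigma(v)\le\delta_kG$. Its value of g is at least the value before smoothing.

*Coarse correction.* Let α=√κ if p≥2, and α=1 if p<2. With the residual ρ of the selected iterate v, compute

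$$r'=\alpha\,\rho\circ\Pi_j,\qquad z=\mathrm{Solve}_{j+1}(r').$$

Propose the update $v+\tau\Pi_jz$ with τ=c₀α/κ, where c₀ is a small constant.

Suppose that g(v)<G/2. Concavity gives ρ(v*−v)≥G/2. By (19), the function $z^*=R_j(v^*-v)$ satisfies $\rho(\Pi_jz^*)\ge G/4$. Lemma 9, (2) and (16) give $E_{j+1}(tz^*/\alpha)\lesssim t^{p_-}G$ for t≤1. Therefore

$$G_{j+1}(r')\ge\max_{0\le t\le1}\big(tG/4-Ct^{p_-}G\big)\ge2cG .$$

By induction, with $\tilde E=E_{j+1}(z)$,

$$\alpha\,\rho(\Pi_jz)\ge\tilde E+cG .$$

Insert this into (17), and use (18) and Lemma 9. The gain is at least

$$\frac{c_0}\kappa\Big(\tilde E+cG-Cc_0(\tilde E+G)\Big)\quad\text{if }p\ge2,$$

$$\frac{c_0}\kappa\Big(\tilde E+cG-C(c_0+c_0^{p-1})\tilde E\Big)\quad\text{if }p<2.$$

All constants here are independent of k. For small c₀ the gain is thus at least c′G/κ, with c′ independent of k.

Repeat smoothing and coarse correction m=⌈κ/c′⌉ times. No round decreases g. Each round either ends with g≥G/2 or gains at least c′G/κ. So g≥G/2 at the end. ∎

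Since |p−2|/p<1, we can now **fix k so large that m≤k/2**. From here on, constants may depend on k.

## 6. Proof of Theorem 1

### Contraction

Let a=ε+|∇v|, and apply Proposition 8 to $\omega=a^{p/2}$. By (4), $\xi_\omega\lesssim\xi(v)$. Put

$$r=-\mathcal J'(v),\qquad w=\mathrm{Solve}_0(r).$$

Let $\mathsf Sv$ be whichever of v and $v+\tau_\lambda w$ has smaller energy. The constant $\tau_\lambda$ is chosen below.

Assume that D=D(v)≥λξ(v)². Write $E_a(z)=\int_\Omega\varphi_a(|\nabla z|)$. By (6) and (14),

$$E_0(z)\lesssim E_a(z)+D/\lambda,\qquad E_a(z)\lesssim E_0(z)+D/\lambda .$$

For $z=u_{\mathcal T}-v$, convexity gives r(z)≥D, and (3) gives $E_a(z)\approx D$. Hence

$$G_0(r)\ge\max_{0\le t\le1}\big(tD-Ct^{p_-}D/\lambda\big)\ge2c'_\lambda D$$

for some $c'_\lambda>0$. By Proposition 10, $r(w)\ge E_0(w)+c'_\lambda D$. By (3), for τ≤1,

$$\mathcal J(v)-\mathcal J(v+\tau w)\ge\tau\big(E_0(w)+c'_\lambda D\big)-C\tau^{p_-}\big(E_0(w)+D/\lambda\big).$$

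For a sufficiently small constant $\tau=\tau_\lambda$, the right side is at least $c_\lambda D$ with $c_\lambda=\tau_\lambda c'_\lambda/2$.

### Cost of the setup

The sum $\sum_j\#\mathcal T_j$ need not be O(N), so we never list the meshes $\mathcal T_j$ separately.

1. Compute n(S) for all S∈𝔽 in one upward pass. Group the simplices by the largest j for which they are j-heavy.
2. Refine $\mathcal T_L$ successively to $\mathcal T_{L-1},\dots,\mathcal T_0$, treating parents before children. This takes fewer than N bisections in total. For each S∈𝔽, record the interval of levels j for which $S\in\mathcal T_j$.
3. For each S∈𝔽, list all S′∈𝔽 with |gen S−gen S′|≤C and dist(S,S′)≤$Ch_S$, where C is a sufficiently large constant. These lists have bounded length. They can be found from the top down, because nearby simplices of equal generation have nearby parents.
4. For j≥1, whether $S\in\mathcal A_j$ depends only on which members of its list belong to $\mathcal T_j$. Indeed, one has to explore only boundedly many elements to decide whether a band is short or a component is small. The levels therefore split into O(1) intervals on each of which the answer is constant. Evaluate it once per interval.

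This lists all active sets in $O(N+\sum_j\#\mathcal A_j)=O(N)$ operations.

By Lemma 5, the two relations, the prolongations and the families $\mathcal B_j$ involve only simplices in the list of an active element. They cost O(1) per active element. In particular, by Lemma 6, the basis attached to a small component comes from a linear system of bounded size. Proposition 8 then supplies the $b_X$ in O(N) operations.

### Cost of the cycle

Store $v\in V_j$ by its gradients on $\mathcal A_j$. Store a functional by vectors $r_X\in\mathbb R^d$ with

$$r(v)=\sum_{X\in\mathcal A_j}r_X\cdot\nabla v|_X .$$

Each difference $z(x_B)-z(x)$ in the definition of $\Phi_j$ is a sum of boundedly many edge increments. So the prolongation acts on gradient arrays by a matrix with boundedly many entries per row and column. Its transpose maps ρ to $\rho\circ\Pi_j$. A smoothing step or an evaluation of g costs $O(\#\mathcal A_j)$.

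On level 0 we convert between this representation and nodal values using a spanning forest of the edge graph rooted at the boundary vertices. Nodal values are sums of edge increments along the forest. A nodal functional is rewritten in terms of edge increments by taking subtree sums. Both conversions cost O(N).

The cost $T_j$ of $\mathrm{Solve}_j$ thus satisfies $T_j\le CN/k^j+mT_{j+1}$, with $T_L=O(1)$. Since m≤k/2,

$$T_0\lesssim N\sum_{j\ge0}(m/k)^j\le2N .$$

This proves Theorem 1. ∎

## 7. Proof of Theorem 2

The argument follows the pattern of [S1, CKNS, GHPS]. The estimator properties are essentially those of [DK, BDK]. We prove them in the form we need. Write

$$\mathsf d(v,w)=\|F(\nabla v)-F(\nabla w)\|_{L^2}.$$

**Lemma 11.** *Let $\mathcal T_*$ refine 𝒯. Let ℛ consist of the elements of 𝒯 within graph distance 2 of $\mathcal T\setminus\mathcal T_*$. For v,w∈S(𝒯) and 𝒰⊂𝒯:*

*(a) $\eta_{\mathcal T}(w,\mathcal U)^2\lesssim\eta_{\mathcal T}(v,\mathcal U)^2+\mathsf d(v,w)^2$.*

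*(b) $\eta_{\mathcal T_*}(v)^2\le\eta_{\mathcal T}(v)^2-c\,\eta_{\mathcal T}(v,\mathcal T\setminus\mathcal T_*)^2$.*

*(c) $\mathsf d(u_{\mathcal T_*},u_{\mathcal T})\lesssim\eta_{\mathcal T}(u_{\mathcal T},\mathcal R)$ and $\mathsf d(u,u_{\mathcal T})\lesssim\eta_{\mathcal T}(u_{\mathcal T})$.*

*(d) $\eta_{\mathcal T_*}(u_{\mathcal T_*})\lesssim\eta_{\mathcal T}(u_{\mathcal T})$.*

*Proof.* For (a), use the triangle inequality and shape regularity on the jump terms, and (6) with (4) on the volume terms.

For (b), note that F(∇v) has no jumps inside elements of 𝒯. Bisection multiplies $h_X$ by $2^{-1/d}$, and $\varphi_b^\sharp(\tau y)\le\tau^{\min(2,p')}\varphi_b^\sharp(y)$ for τ≤1.

For (c), put $v=u_{\mathcal T}$, $w=u_{\mathcal T_*}-v$ and $a_X=\varepsilon+|\nabla v|_X$. Let ℛ′ be the set of elements of 𝒯 touching $\mathcal T\setminus\mathcal T_*$. Then w−Iw vanishes outside ℛ′. By (1), the two Euler–Lagrange equations and integration by parts,

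$$\mathsf d(u_{\mathcal T_*},v)^2\lesssim\sum_{X\in\mathcal R'}\Big(\int_X|f|\,|w-Iw|+\int_{\partial X\cap\Omega}|[A(\nabla v)]|\,|w-Iw|\Big).$$

On ∂X we have $\varphi^\sharp_{a_X}(|[A(\nabla v)]|)\lesssim|[F(\nabla v)]|^2$, by (1)–(3). So (5), (8) and Jensen's inequality bound the right side, for any δ∈(0,1), by

$$C_\delta\,\eta_{\mathcal T}(v,\mathcal R')^2+\delta\sum_{X\in\mathcal R'}\int_{N^1(X)}\varphi_{a_X}(|\nabla w|).$$

On each element X′⊂N¹(X), change the shift from $a_X$ to $a_{X'}$ by (6). By (4), the error is controlled by the jumps of F(∇v) in a vertex star containing X and X′. By (3), the last sum is therefore at most

$$C\,\mathsf d(u_{\mathcal T_*},v)^2+C\eta_{\mathcal T}(v,\mathcal R)^2 .$$

Choose δ small and absorb. The same proof applies to u, with ℛ′=ℛ=𝒯.

Part (d) follows from (a) on $\mathcal T_*$, together with (b) and (c). ∎

### Linear convergence

Write $D_n=D(v^n)$ and $\zeta_n=\mathcal J(v^n)-\mathcal J(\mathsf Sv^n)$. By Lemma 11(a) and (c), for γ≤1,

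$$\Delta_n\lesssim D_n+\eta_n^2. \tag{20}$$

In the rest of this subsection, constants may depend on λ.

In a solver step, $\eta_n^2\lesssim\zeta_n$. Also $D_n\lesssim\zeta_n$: either $D_n\ge\lambda\eta_n^2\ge\lambda\xi(v^n)^2$ and Theorem 1 applies, or $D_n<\lambda\eta_n^2\lesssim\zeta_n$. Since

$$\mathsf d(v^n,v^{n+1})^2\lesssim D_n+D_{n+1}\le2D_n,$$

Lemma 11(a) gives $\eta_{n+1}^2\lesssim\zeta_n$. Fix γ so small that $\gamma\eta_{n+1}^2\le\zeta_n/2$ in every solver step. Then $\Delta_{n+1}\le\Delta_n-\zeta_n/2$, while $\Delta_n\lesssim\zeta_n$ by (20).

In a refinement step, Theorem 1 forces

$$D_n\le\lambda\eta_n^2, \tag{21}$$

since otherwise $\zeta_n\ge c_\lambda D_n>c_\lambda\lambda\eta_n^2$. Hence $\Delta_n\approx\eta_n^2$. Lemma 11(b) gives $\Delta_{n+1}\le\Delta_n-c\gamma\theta\eta_n^2$.

In both cases $\Delta_{n+1}\le\varrho\Delta_n$ with a fixed ϱ<1.

### The number of marked elements

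Assume $\|u\|_s<\infty$. Consider a refinement step with $\Delta_n>0$, and write 𝒯=𝒯ⁿ and v=vⁿ. Let $\mathcal T_*$ be any refinement of 𝒯.

On $\mathcal T\cap\mathcal T_*$ the indicators of v are the same for both meshes. So Lemma 11(a) on $\mathcal T_*$ gives

$$\eta_n^2\lesssim\eta_{\mathcal T}(v,\mathcal R)^2+\eta_{\mathcal T_*}(u_{\mathcal T_*})^2+\mathsf d(u_{\mathcal T_*},v)^2 .$$

By Lemma 11(c) and (a), the last term is at most $C\eta_{\mathcal T}(v,\mathcal R)^2+CD_n$. With (21) we obtain

$$\eta_n^2\le C_1\big(\eta_{\mathcal T}(v,\mathcal R)^2+\eta_{\mathcal T_*}(u_{\mathcal T_*})^2+\lambda\eta_n^2\big), \tag{22}$$

where C₁ does not depend on θ or λ. Put θ₀=1/(3C₁), and let θ,λ≤θ₀.

By the definition of $\|u\|_s$, for any c>0 there is a mesh 𝒯′ with

$$\eta_{\mathcal T'}(u_{\mathcal T'})\le c\eta_n,\qquad\#\mathcal T'-\#\mathcal T_\circ\le\big(\|u\|_s/(c\eta_n)\big)^{1/s}.$$

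Let $\mathcal T_*$ be the common refinement of 𝒯 and 𝒯′ from (G3). For a small constant c, Lemma 11(d) gives $\eta_{\mathcal T_*}(u_{\mathcal T_*})^2\le\theta_0\eta_n^2$. Then (22) yields $\eta_{\mathcal T}(v,\mathcal R)^2\ge\theta_0\eta_n^2$. So ℛ satisfies the marking criterion, and the minimality of $\mathcal M_n$ gives

$$\#\mathcal M_n\le\#\mathcal R\lesssim\#\mathcal T_*-\#\mathcal T\lesssim\|u\|_s^{1/s}\Delta_n^{-1/(2s)}.$$

Here and below, constants may depend on s, θ and λ.

### Total work

We may assume $\Delta_n>0$. By (G3) and the geometric decay of the $\Delta_i$,

$$\#\mathcal T^i-\#\mathcal T_\circ\lesssim\|u\|_s^{1/s}\Delta_i^{-1/(2s)}\qquad(i\le n).$$

Each step has linear cost. For the solver this is Theorem 1, and for minimal marking it is proved in [PP]. Since $n+1\lesssim(\Delta_0/\Delta_n)^{1/(2s)}$, summing a second geometric series gives

$$W_n\lesssim\sum_{i\le n}\#\mathcal T^i\lesssim\big(\|u\|_s+\Delta_0^{1/2}\big)^{1/s}\Delta_n^{-1/(2s)}.$$

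Finally, $\mathsf d(u,v^n)^2+\eta_n^2\approx\Delta_n$ by (3). This proves Theorem 2. ∎
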